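\documentclass[11pt]{article}

\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\bx}{\nopagebreak\hfill\rule{2mm}{2mm}\medskip}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Act}{\mathrm{Act}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{\bf Recovering an ergodic action from the group subalgebra of its crossed product}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $T$ be a free ergodic measure-preserving action of a countable group $G$ on $(X,\mu)$. Neshveyev and St{\o}rmer conjectured that for weakly mixing actions of abelian groups the inclusion $L(G)\subset L^\infty(X,\mu)\rtimes G$ determines the group and the action. Chifan and Das asked when this is so for groups with infinite conjugacy classes (icc). Our main result is that it is so for every icc group and every action of positive Rokhlin entropy, and more generally for every action which is not disjoint from some mixing Gaussian action. Every isomorphism of inclusions then comes from a conjugacy, a character and an inner automorphism. It follows that Rokhlin entropy is an invariant of the inclusion for all free ergodic actions of icc groups. In the abelian case we prove the conjecture for the generic measure-preserving transformation, for the generic action of any group of unbounded exponent, and for all free weakly mixing Gaussian actions, their free factors and their weakly mixing extensions.
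\end{abstract}

\section{Introduction}

A free ergodic measure-preserving action $T$ of a countable group $G$ on a Lebesgue space $(X,\mu)$ gives rise to a II$_1$-factor $R_T=L^\infty(X,\mu)\rtimes G$, which comes with the Cartan subalgebra $C_T=L^\infty(X,\mu)$ and the group algebra $S_T=L(G)$. The position of $C_T$ in $R_T$ records the orbit equivalence relation. What the position of $S_T$ records is much less understood. Neshveyev and St{\o}rmer~\cite{NS} conjectured that for weakly mixing actions of abelian groups it records the group and the action. Chifan and Das~\cite{CD} asked for which actions of icc groups the same is true. Our aim is to answer these questions for large classes of actions.

In Section~\ref{s2} we recall the known cases and show that the canonical unitaries of an abelian group, taken up to automorphisms of $R_T$, determine any free ergodic action. So for abelian groups it suffices to recover the group law on the spectrum of the masa $S_T$.

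For Bernoulli shifts the spectral invariant of $S_T$ considered in~\cite{NS} says nothing about this group law. In Section~\ref{s3} we show that for a generic action it determines the group law completely. This proves the conjecture for the generic transformation, which is rigid and has zero entropy, and for such examples as Chacon's transformation.

In Section~\ref{s4} we study actions joined with a Gaussian action. We show that a commutation relation in $R_T$ survives, on average, when the two commuting elements are projected to two independent copies of the Gaussian crossed product. As a first application we prove the conjecture for weakly mixing Gaussian actions of abelian groups with arbitrary spectral measure.

In Section~\ref{s5} we prove our main result. For an arbitrary icc group, $S_T$ determines every free ergodic action that has a non-trivial joining with a mixing Gaussian action, and we describe all isomorphisms of the inclusions. By Seward's factor theorem~\cite{Se} this covers all actions of positive Rokhlin entropy. No mixing or splitting assumption is made on $T$, and nothing is assumed about the second action.

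We do not settle either question in full. Our theorems cover neither all weakly mixing transformations nor all mixing actions of icc groups.

\section{Preliminaries on crossed products}\label{s2}

All groups are countably infinite, and all actions are measure-preserving actions on Lebesgue spaces. For every action of $G$ we write $\alpha_g$ for the induced automorphisms of $L^\infty$ and $u_g$ for the canonical unitaries in the crossed product. The trace-preserving conditional expectation onto a subalgebra $P$ is denoted by $E_P$.

Let $T$ be free and ergodic. We say that $S_T$ {\it determines} $T$ if the following holds. Whenever $T'$ is an action of a group $\Lambda$ on $(X',\mu')$ and $\gamma\colon R_T\to R_{T'}$ is an isomorphism with $\gamma(S_T)=S_{T'}$, there is an isomorphism $\beta\colon\Lambda\to G$ such that the actions $s\mapsto T_{\beta(s)}$ and $T'$ are conjugate.

Given such a $\gamma$, we identify the two crossed products and write
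$$
M=B\rtimes G=D\rtimes\Lambda,\qquad A=L(G)=L(\Lambda),
$$
where $B=L^\infty(X)$ and $D=L^\infty(X')$. The canonical unitaries of $\Lambda$ are denoted by $v_s$. Since $M$ is a factor, $T'$ is ergodic and both decompositions give the same trace $\tau$. If $G$ is abelian or icc, then so is $\Lambda$. We shall often use that $D$ commutes with $v_sDv_s^*=D$ and that
\begin{equation}\label{e2.1}
L^2(M)=\bigoplus_{s\in\Lambda}L^2(D)v_s .
\end{equation}

For weakly mixing actions of abelian groups the desired conclusion was obtained in~\cite{NS} when $B$ and $D$ are inner conjugate. Popa~\cite{Po1} extended this to non-abelian groups, so that weakly mixing actions whose crossed product has a unique Cartan subalgebra are determined by $S_T$. He also removed the assumption of inner conjugacy for clustering actions, in particular for Bernoulli shifts. His method was developed by Ioana~\cite{Io}, and by Boutonnet~\cite{Bo} for mixing Gaussian actions of icc groups. Chifan and Das~\cite{CD} proved that $S_T$ determines $T$ when $G$ is icc and $T$ is a non-trivial mixing extension of a free distal action.

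In the rest of this section $G$ is abelian. The next theorem does not assert that $\gamma$ maps $C_T$ onto an inner conjugate of $C_{T'}$, and the conjugacy it produces is not canonical.

\begin{theorem}\label{2.1}
Let $T$ be a free ergodic action and $T'$ any action of the same abelian group~$G$. If there is an isomorphism $R_T\to R_{T'}$ which maps $u_g$ to $v_g$ for all $g\in G$, then $T$ and $T'$ are conjugate.
\end{theorem}

\noindent{\it Proof.} We have $v_g=u_g$ in $M$. Represent $M$ on $L^2(X)\otimes\ell^2(G)$ by
$$
\iota(b)=\sum_h\alpha_{h^{-1}}(b)\otimes e_h\quad(b\in B),\qquad \iota(u_g)=1\otimes\lambda_g,
$$
where $e_h$ is the projection onto $\C\delta_h$ and $\lambda$ is the regular representation. Then $\iota(M)\subset L^\infty(X)\bar\otimes B(\ell^2(G))$, and for $x\in M$
\begin{equation}\label{e2.2}
(\alpha_g\otimes\id)\iota(x)=\iota(u_gxu_g^*),\qquad 1\otimes(\mu\otimes\id)\iota(x)=\iota(E_A(x)).
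\end{equation}

Let $f\in L^\infty(X)$, $d\in D$ and $z=(f\otimes1)\iota(d)$. By (\ref{e2.2}), all the elements $(\alpha_g\otimes\id)(z)$ commute with $\iota(D)$. By the mean ergodic theorem, so does $1\otimes(\mu\otimes\id)(z)$. Let $\mathcal A$ be the von Neumann algebra generated by all the slices $(\mu\otimes\id)(z)$. Then $1\otimes\mathcal A$ commutes with $\iota(D)$, and taking slices once more we see that $\mathcal A$ is abelian. By definition of $\mathcal A$ we have $\iota(D)\subset L^\infty(X)\bar\otimes\mathcal A$.

Write $\mathcal A=L^\infty(\Xi)$ and decompose $\ell^2(G)$ into a direct integral over $\Xi$. The normal homomorphism $\iota\colon L^\infty(X')\to L^\infty(X\times\Xi)$ is given by a measurable map $(x,t)\mapsto F_t(x)\in X'$. Since $E_A(d)=\tau(d)1$ for $d\in D$, the second identity in (\ref{e2.2}) shows that $F_t$ is measure-preserving for almost all $t$. The first one shows that $F_tT_g=T'_gF_t$.

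Let $P_t$ be the projection of $L^2(X)$ onto the functions factoring through $F_t$. The projection $\int^\oplus P_t\otimes1$ fixes the vectors $\iota(d)(1\otimes\delta_g)$, $d\in D$, $g\in G$, and these are total by~(\ref{e2.1}). Hence $P_t=1$, so $F_t$ is an isomorphism for almost all $t$.
\bx

We write the dual group $K=\hat G$ additively and denote its Haar measure by $dp$. Identify $A$ with $L^\infty(K)$, so that $u_g(p)=\la p,g\ra$. The second description of $A$ gives an isomorphism of measure spaces $\phi\colon K\to\hat\Lambda$ such that $v_s(p)=\la\phi(p),s\ra$. Call a finite measure on $K$ {\it faithful} if its support generates a dense subgroup.

\begin{lemma}\label{2.2}
Suppose there is a faithful measure $\nu$ on $K$ such that
\begin{equation}\label{e2.3}
\phi(p)+\phi(p+a+b)=\phi(p+a)+\phi(p+b)
\end{equation}
for almost all $(p,a,b)$ with respect to $dp\times\nu\times\nu$. Then $T$ and $T'$ are conjugate with respect to an isomorphism of the groups.
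\end{lemma}

\noindent{\it Proof.} Fix $s\in\Lambda$ and put $f_a(p)=v_s(p+a)\overline{v_s(p)}$. By (\ref{e2.3}) and the continuity of translations in $L^2(K)$, the function $f_a$ is invariant under translation by $b$ for all $a$ and $b$ in the support of $\nu$. Hence $f_a$ is constant. So $v_s$ is an eigenfunction for a dense group of translations, and therefore $v_s=\chi(s)u_{\beta(s)}$ for some $\chi(s)\in\T$ and $\beta(s)\in G$.

Clearly $\chi$ is a character and $\beta$ is a homomorphism. Since the $v_s$ form an orthonormal basis of $L^2(A)$, $\beta$ is bijective. After removing $\chi$ by the dual action of $\hat\Lambda$ we can apply Theorem~\ref{2.1}.
\bx

\section{Spectral invariants}\label{s3}

In this section $G$ is abelian. The actions of $G$ on a fixed non-atomic Lebesgue space, with the weak topology, form a Polish space $\Act(G)$.

\begin{theorem}\label{3.1}
Suppose that for each $m\ge1$ the group $\{g^m\mid g\in G\}$ is either trivial or infinite. Then the free weakly mixing actions $T$ which are determined by $S_T$ form a residual subset of $\Act(G)$.
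\end{theorem}

The assumption holds for all groups of unbounded exponent, in particular for $\Z^d$, and also for the groups $\bigoplus_\N\Z/n\Z$, $n\ge2$.

Let $\sigma_T$ be a probability measure on $K$ representing the maximal spectral type of $T$ on $L^2(X)\ominus\C$. We say that $T$ has the {\it simple convolution property} if there is a set $Q\subset K\times K$ of full measure with respect to $\sigma_T\times\sigma_T$ on which the sum $a+b$ determines the unordered pair $\{a,b\}$. The theorem will follow from the next two propositions.

\begin{proposition}\label{3.2}
If $T$ is free, weakly mixing and has the simple convolution property, then $S_T$ determines $T$.
\end{proposition}

\noindent{\it Proof.} The left and right actions of $A$ on $L^2(M)\ominus L^2(A)$ define a measure class on $K\times K$. By \cite[Proposition~3.1]{NS} it is the class of the distribution of $(p,p+a)$, where $p$ and $a$ are independent with distributions $dp$ and $\sigma_T$. The same description applies to $T'$. Disintegrating over the first variable, we find that for almost all $p$ the map $\phi$ carries $\delta_p*\sigma_T$ to a measure equivalent to $\delta_{\phi(p)}*\sigma_{T'}$. In particular $\sigma_{T'}$, like $\sigma_T$, has no atoms.

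Let $\rho$ be the distribution of $(p,p+a,p+a+b)$, where $b$ is an independent copy of $a$, and define $\rho'$ on $\hat\Lambda^3$ in the same way. Applying the previous remark at $p$ and at $p+a$, we see that $\phi\times\phi\times\phi$ carries $\rho$ to a measure equivalent to $\rho'$.

The involution $(q_0,q_1,q_2)\mapsto(q_0,q_0-q_1+q_2,q_2)$ of $\hat\Lambda^3$ exchanges the two increments. So it preserves $\rho'$, and its set of fixed points is null because $\sigma_{T'}$ has no atoms. Transporting it to $K^3$ we obtain a transformation which is non-singular for $\rho$ and has the form
$$
(p,p+a,p+a+b)\mapsto(p,p+a',p+a'+b'),
$$
with $a'+b'=a+b$ and $a'\ne a$ almost everywhere. By non-singularity, both $(a,b)$ and $(a',b')$ lie in $Q$ almost everywhere. Hence $a'=b$, which is exactly (\ref{e2.3}) with $\nu=\sigma_T$. Since $T$ is free, $\sigma_T$ is faithful, and Lemma~\ref{2.2} applies.
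\bx

For $G=\Z$ the next result is known from the work of Katok, Ageev and Ryzhikov on spectral multiplicities, see the survey~\cite{Da}. We give a proof which covers the other groups as well.

\begin{proposition}\label{3.3}
Under the assumption of Theorem~\ref{3.1}, the free weakly mixing actions with the simple convolution property form a residual subset of $\Act(G)$.
\end{proposition}

\noindent{\it Proof.} The conjugacy class of any free action is dense in $\Act(G)$ \cite[Claim~18]{FW}. Freeness and weak mixing are $G_\delta$ conditions satisfied by Bernoulli shifts, so they are generic.

Fix a dense sequence $\{f_i\}_i$ in $L^2(X)\ominus\C$. Let $\sigma_{T,r}$ be the sum of the spectral measures of $f_1,\dots,f_r$; it depends weakly$^*$ continuously on $T$. For $g\in G$ and $\eps>0$ let $O(r,g,\eps)$ be the open set of those $T$ for which there exists $P\in C(K)$ with
\begin{equation}\label{e3.1}
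\iint\bigl|P(a+b)-\la a,g\ra-\la b,g\ra\bigr|^2\,d\sigma_{T,r}(a)\,d\sigma_{T,r}(b)<\eps .
\end{equation}
Suppose $T$ lies in all these sets. Then for each $r$ the functions $\la a,g\ra+\la b,g\ra$ coincide with Borel functions of $a+b$ on a set $Q_r$ of full measure for $\sigma_{T,r}\times\sigma_{T,r}$. These functions determine the measure $\delta_a+\delta_b$. The measure classes of $\sigma_{T,r}$ increase to that of $\sigma_T$, so $T$ has the simple convolution property with $Q=\bigcup_k\bigcap_{r\ge k}Q_r$.

It remains to prove that $O(r,g,\eps)$ meets every non-empty open set $U$. Let $n$ be the exponent of $G$, with $n=0$ if it is unbounded. Let $\Theta=\{z\in\T\mid z^n=1\}$, so that $\hat\Theta=\Z/n\Z$. For $k\notin n\Z$ the group $kK$ is infinite by assumption, so the fibers of the map $p\mapsto kp$ are null sets. Hence independent Haar distributed points of $K$ almost surely satisfy no non-trivial linear relation over $\Z/n\Z$.

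For a dense sequence $\{p_j\}_j$ in $K$, the action of $G$ on $\Theta^\N$ which multiplies the $j$-th coordinate by $\la p_j,h\ra$, $h\in G$, is free. So we may assume that $X=\Theta^\N$ and that this action lies in~$U$. Choose finite linear combinations $f_i'$ of non-trivial characters of $\Theta^\N$ so close to $f_i$ that, for any action and any $P$ with $|P|\le2$, replacing the $f_i$ by the $f'_i$ changes the integral in (\ref{e3.1}) by less than $\eps/2$.

Take large integers $N$ and $m$, with $N$ so large that the $f'_i$ depend only on the first $N$ coordinates. Write $X=\Theta^N\times X_1$ and partition $X_1$ into sets $V_1,\dots,V_m$ of equal measure. Choose points $p^{(1)},\dots,p^{(m)}\in K^N$ close to $(p_1,\dots,p_N)$, whose $mN$ coordinates satisfy no non-trivial relation over $\Z/n\Z$. Let $h\in G$ act on $\Theta^N\times V_l$ by multiplying the $j$-th coordinate of $\Theta^N$ by $\la p_j^{(l)},h\ra$. If $N$ is large and the points are close enough, this new action lies in $U$.

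For the new action the sum of the spectral measures of the $f'_i$ has the form $m^{-1}\sum_l\nu_l$. Here $\nu_l$ has mass $c=\sum_i\|f_i'\|_2^2$ and is supported on finitely many points $k\cdot p^{(l)}$ with $0\ne k\in(\Z/n\Z)^N$. Consider the pairs $(a,b)$ taken from the supports of $\nu_l$ and $\nu_{l'}$ with $l\ne l'$. Among such pairs the sum determines $\{a,b\}$. So there is $P\in C(K)$ with $|P|\le2$ for which the integrand in (\ref{e3.1}) vanishes at all of them. The remaining pairs contribute at most $16c^2/m$, which is less than $\eps/2$ for large $m$.
\bx

\noindent{\bf Remark.} Let $G=\Z$, and suppose that $c_0+c_1U$, with $c_0c_1\ne0$, is a weak limit of powers of the Koopman operator $U$. Then $(c_0+c_1z)(c_0+c_1z')$, and hence $z+z'$, is almost everywhere a function of $zz'$ on $\T\times\T$. Thus $T$ has the simple convolution property. In this way Proposition~\ref{3.2} applies to Chacon's transformation and to weakly mixing transformations admitting the $(n,n+1)$-approximation of Katok and Stepin, see~\cite{Da,Ry}.

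\section{Gaussian actions}\label{s4}

Let $\pi$ be an orthogonal representation of $G$ on a separable real Hilbert space $\mathcal H$. The corresponding Gaussian action lives on a probability space $\Omega$. The algebra $L^\infty(\Omega)$ is generated by unitaries $W(\xi)$, $\xi\in\mathcal H$, such that
$$
W(\xi)W(\eta)=W(\xi+\eta),\qquad \tau(W(\xi))=e^{-\|\xi\|^2/2},\qquad \alpha_g(W(\xi))=W(\pi_g\xi).
$$
It is weakly mixing, respectively mixing, exactly when $\pi$ is, see~\cite{KL}.

\begin{theorem}\label{4.1}
Let $T$ be a free weakly mixing action of an abelian group. Suppose that $T$ has a free Gaussian factor, or that $T$ is a factor of a weakly mixing Gaussian action. Then $S_T$ determines $T$.
\end{theorem}

We shall deduce this from a proposition which will also be used in the next section. So from now on $G$ is either abelian or icc.

Let $\tilde X$ be an ergodic $G$-space which has as factors both $X$ and a weakly mixing Gaussian space $\Omega$. Let $Z$ be the maximal distal factor of $\tilde X$. By the Furstenberg--Zimmer theorem the relative product $\tilde X\times_Z\tilde X$ is ergodic, and $Z$ is independent of $\Omega$ because distal and weakly mixing actions are disjoint (see~\cite{Gl,Zi}). So $Y=\Omega\times Z$ is a factor of $\tilde X$. Put
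$$
\tilde M=L^\infty(\tilde X)\rtimes G,\quad N=L^\infty(Y)\rtimes G,\quad N_0=L^\infty(Z)\rtimes G,\quad N^{(2)}=L^\infty(\Omega\times\Omega\times Z)\rtimes G .
$$
We regard $M$, $N$ and $N_0$ as subalgebras of $\tilde M$ and write $E=E_N$. The two copies of $\Omega$ give embeddings $j_1,j_2\colon N\to N^{(2)}$, which are the identity on $N_0$. For $y\in\tilde M$ and $s\in\Lambda$ we write $y_s=v_syv_s^*$.

Fix a symmetric probability measure $\kappa$ on $\Lambda$ with full support, and put $\E_nf=\sum_s\kappa^{*n}(s)f(s)$. By the spectral theorem, for every unitary representation $\rho$ of $\Lambda$ the operators $\E_n\rho$ converge strongly to the projection onto the invariant vectors. Call a bounded function $f$ on $\Lambda$ {\it null} if $\E_n|f|\to0$. Null functions form a uniformly closed linear space, invariant under $s\mapsto s^{-1}$.

\begin{proposition}\label{4.2}
Let $x,y\in\tilde M$ be such that $x$ commutes with $y_s$ for all $s\in\Lambda$. Then the function
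$$
s\mapsto\bigl\|[\,j_1(E(x)),\,j_2(E(y)_s)\,]\bigr\|_2
$$
is null.
\end{proposition}

\noindent{\it Proof of Theorem~\ref{4.1}.} Take $\tilde X=X$ in the first case and $\tilde X=\Omega$ in the second. Then $Z$ is a point. The closure $\mathcal K$ of $E(L^2(X))$ is $L^2(\Omega)$ in the first case and $L^2(X)$ in the second, so its maximal spectral type $\nu$ is faithful.

Write $L^2(\Omega)$ as a direct integral of spaces $\mathcal L_a$, $a\in K$, with $\alpha_g$ acting by $\la a,g\ra$. Represent $x=\sum_gx_gu_g\in N$ by the function $\hat x(p,a)=\sum_g\la p,g\ra x_g(a)\in\mathcal L_a$. Right and left multiplication by $w\in A$ become multiplication by $w(p)$ and $w(p+a)$. In the same way elements of $N^{(2)}$ are represented by functions of $(p,a,b)$ with values in $\mathcal L_a\otimes\mathcal L_b$. The elements $j_1(x)j_2(y)$ and $j_2(y)j_1(x)$ correspond to
$$
\hat x(p+b,a)\otimes\hat y(p,b)\qquad\text{and}\qquad\hat x(p,a)\otimes\hat y(p+a,b).
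$$
Replacing $y$ by $y_s$ multiplies these two functions by
$$
\la\phi(p+b)-\phi(p),s\ra\qquad\text{and}\qquad\la\phi(p+a+b)-\phi(p+a),s\ra .
$$
Where (\ref{e2.3}) fails, these are distinct characters of $\Lambda$. So the average $\E_n$ of the squared norm of the difference converges there to the sum of the two squared norms. By Proposition~\ref{4.2} we conclude that for $x,y\in E(D)$
$$
\hat x(p+b,a)\otimes\hat y(p,b)=0
$$
almost everywhere on the set where (\ref{e2.3}) fails.

By (\ref{e2.1}) the set $E(D)A$ is total in $\mathcal K\otimes\ell^2(G)$. Hence there is a sequence of elements $x\in E(D)$ such that, for $dp\times\nu$-almost every $(p,a)$, one of the vectors $\hat x(p,a)$ is non-zero. Thus (\ref{e2.3}) holds almost everywhere for $dp\times\nu\times\nu$, and Lemma~\ref{2.2} applies.
\bx

We prove Proposition~\ref{4.2} in four lemmas. They use only that the $v_s$ form a group of unitaries generating $A$. For $w\in A$ we write $w=\sum_gw(g)u_g$.

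We shall repeatedly reduce statements about products such as $xy_sx'y'_s$ to the case of simple elements. This is done by Kaplansky's theorem: bounded approximation of the factors in $\|\cdot\|_2$ approximates the product in $\|\cdot\|_2$, uniformly in $s$.

\begin{lemma}\label{4.3}
Let $\varphi\ge0$ be a matrix coefficient of a unitary representation $\rho$ of $G$ without non-zero invariant vectors. Then the function $s\mapsto\sum_g|v_s(g)|^2\varphi(g)$ is null.
\end{lemma}

\noindent{\it Proof.} Let $\varphi(g)=\la\rho_g\xi,\eta\ra$. The space $H_\rho\otimes\ell^2(G)$ is an $A$-bimodule, with $u_g$ acting on the left by $\rho_g\otimes\lambda_g$ and on the right by right translation on $\ell^2(G)$. Our function is non-negative and equals $\la v_s(\xi\otimes\delta_e)v_s^*,\eta\otimes\delta_e\ra$. So it suffices to check that the bimodule has no non-zero $A$-central vectors.

If $\sum_g\xi_g\otimes\delta_g$ is central, then $\rho_h\xi_g=\xi_{hgh^{-1}}$. Hence $\xi_g=0$ unless $g$ has a finite conjugacy class. In that case $g$ is central, since $G$ is abelian or icc. Then $\xi_g$ is invariant, so it is zero as well.
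\bx

The functoriality of the Gaussian construction gives an equivariant measure-preserving transformation of $\Omega\times\Omega$,
$$
(\omega,\zeta)\mapsto(\omega',\omega'')=\Bigl(\frac{\omega+\zeta}{\sqrt2},\frac{\omega-\zeta}{\sqrt2}\Bigr).
$$
Let $\{\mu_{\omega,z}\}$ be the disintegration of the measure on $\tilde X$ over $Y$. Define a self-joining of $\tilde X$ by
$$
J=\int\mu_{\omega,z}\times\mu_{\omega',z}\ d\omega\,d\zeta\,dz .
$$
The proof of the next lemma adapts the reflection argument in Popa's cocycle superrigidity theorem~\cite{Po2}.

\begin{lemma}\label{4.4}
The joining $J$ is ergodic.
\end{lemma}

\noindent{\it Proof.} Since $\Omega$ is weakly mixing, an invariant function on the product of any $G$-space with $\Omega$ does not depend on the $\Omega$-variable.

Let $F$ be a bounded invariant function on $(\tilde X\times\tilde X,J)$. For almost all $(\omega,\zeta,z)$ it is the kernel of two Hilbert--Schmidt operators
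$$
F'\colon L^2(\mu_{\omega',z})\to L^2(\mu_{\omega,z}),\qquad F''\colon L^2(\mu_{\omega'',z})\to L^2(\mu_{\omega,z}).
$$
The kernel of $F'F'^*$ is an invariant function on $(\tilde X\times_Y\tilde X)\times\Omega$, the last variable being $\zeta$. So it does not depend on $\zeta$. Replacing $\zeta$ by $-\zeta$ we get $F'F'^*=F''F''^*$.

On the other hand, $\omega'$ and $\omega''$ are independent and determine $\omega$. So the kernel of $F'^*F''$ is an invariant function on $\tilde X\times_Z\tilde X$, hence a constant. Thus the range of
$$
F'^*F''F''^*=F'^*F'F'^*
$$
consists of constant functions, and the same is then true for $F'^*$. This means that $F$ depends on its second argument only through $(\omega',z)$. So $F$ is an invariant function on $\tilde X\times\Omega$, and therefore it is constant.
\bx

Let $\Pi_n$ be the projection of $L^2(\tilde X)$ onto the tensor product of the $n$-th Wiener chaos of $\Omega$ with $L^2(Z)$. We extend it to $L^2(\tilde M)$ by $\Pi_n(bu_g)=\Pi_n(b)u_g$. It is $A$-bimodular and commutes with taking adjoints, and $\sum_n\Pi_n=E$. Since $\omega$ and $\omega'$ have correlation $2^{-1/2}$, Mehler's formula gives
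\begin{equation}\label{e4.1}
\int b\otimes\bar b\,dJ=\sum_{n\ge0}2^{-n/2}\|\Pi_nb\|_2^2\qquad\text{for}\ b\in L^\infty(\tilde X).
\end{equation}

\begin{lemma}\label{4.5}
If $x$ commutes with all $y_s$, then the function $\|[E(x),E(y)_s]\|_2$ is null.
\end{lemma}

\noindent{\it Proof.} We first show that for arbitrary $x,y\in\tilde M$ and every $n$ the function
$$
\|\Pi_n(xy_s-E(x)E(y)_s)\|_2
$$
is null. It suffices to show that $\|\Pi_n(xy_s)\|_2$ is null for $x=bu_h$ and $y=b'u_k$, where $b,b'\in L^\infty(\tilde X)$ and either $E(b)=0$ or $E(b')=0$. We have $xy_s=\sum_gv_s(g)\,b\,\alpha_{hg}(b')u_{hgk}v_s^*$. Hence by (\ref{e4.1})
$$
\|\Pi_n(xy_s)\|_2^2=\sum_g|v_s(g)|^2\|\Pi_n(b\,\alpha_{hg}(b'))\|_2^2\le2^{n/2}\sum_g|v_s(g)|^2\varphi(g),
$$
where
$$
\varphi(g)=\int(b\otimes\bar b)\,\alpha_{hg}(b'\otimes\bar b')\,dJ\ge0 .
$$
By (\ref{e4.1}) again, one of the functions $b\otimes\bar b$ and $b'\otimes\bar b'$ has integral zero. So $\varphi$ is a matrix coefficient of the representation on $L^2(J)\ominus\C$, and the claim follows from Lemmas~\ref{4.3} and~\ref{4.4}.

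Taking adjoints we get the same statement for the product $y_sx$. Thus, if $x$ commutes with all $y_s$, the function $\|\Pi_n[E(x),E(y)_s]\|_2$ is null for every $n$.

It remains to check that for $x,y\in N$ the series $\sum_n\|\Pi_n(xy_s)\|_2^2$ converges uniformly in $s$. We may take $x=W(\xi)fu_h$ and $y=W(\eta)f'u_k$ with $f,f'\in L^\infty(Z)$, since such elements span a dense $*$-subalgebra of $N$. Then
$$
\|\Pi_n(xy_s)\|_2^2\le\|f\|_\infty^2\|f'\|_\infty^2\sup_g\|\Pi_nW(\xi+\pi_g\eta)\|_2^2\le\|f\|_\infty^2\|f'\|_\infty^2\frac{(\|\xi\|+\|\eta\|)^{2n}}{n!}.
$$
\bx

\begin{lemma}\label{4.6}
For $x,x',y,y'\in N$ the function
$$
\tau(xy_sx'y'_s)-\tau\bigl(j_1(x)j_2(y_s)j_1(x')j_2(y'_s)\bigr)
$$
is null.
\end{lemma}

\noindent{\it Proof.} Let $x_i=W(\xi_i)f_i$ with $f_i\in L^\infty(Z)$, $i=1,\dots,4$, and put $\xi_5=\xi_1$. Define $m_i\colon A\to A$ by
$$
m_i(a)=e^{(\|\xi_i\|^2+\|\xi_{i+1}\|^2)/2}\,E_A\bigl(W(\xi_i)\,a\,W(\xi_{i+1})\bigr).
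$$
This is a bounded normal map, and $m_i(u_g)=e^{-\la\xi_i,\pi_g\xi_{i+1}\ra}u_g$. We claim that for $a_i\in A$
\begin{equation}\label{e4.2}
\begin{split}
&\tau(x_1a_1x_2a_2x_3a_3x_4a_4)\\
&\qquad=\tau\bigl(j_1(x_1)m_1(a_1)j_2(x_2)m_2(a_2)j_1(x_3)m_3(a_3)j_2(x_4)m_4(a_4)\bigr).
\end{split}
\end{equation}
By normality it is enough to take $a_i=u_{g_i}$, and both sides vanish unless $g_1g_2g_3g_4=e$. Put $\zeta_i=\pi_{g_1\cdots g_{i-1}}\xi_i$ for $i=1,\dots,5$, so that $\zeta_5=\zeta_1$. The two sides contain the same integral over $Z$, and their Gaussian factors agree because
$$
\|\zeta_1+\zeta_2+\zeta_3+\zeta_4\|^2=\|\zeta_1+\zeta_3\|^2+\|\zeta_2+\zeta_4\|^2+2\sum_{i=1}^4\la\zeta_i,\zeta_{i+1}\ra
$$
and $\la\zeta_i,\zeta_{i+1}\ra=\la\xi_i,\pi_{g_i}\xi_{i+1}\ra$.

To prove the lemma we may assume that $x,y,x',y'$ are the elements $x_iu_{h_i}$. Then we apply (\ref{e4.2}) with $a_i=u_{h_i}v_s^{\pm1}$. There is a constant $c$, independent of $s$, such that
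$$
\|m_i(a_i)-a_i\|_2^2\le c\sum_g|v_s^{\pm1}(g)|^2\la\xi_i,\pi_{h_ig}\xi_{i+1}\ra^2 .
$$
Since $\pi\otimes\pi$ has no non-zero invariant vectors, this is null by Lemma~\ref{4.3}. So we can remove the maps $m_i$ from (\ref{e4.2}), one at a time, with a null error.
\bx

\noindent{\it Proof of Proposition~\ref{4.2}.} For $x,y\in N$, expand $\|[x,y_s]\|_2^2$ and $\|[j_1(x),j_2(y_s)]\|_2^2$ into four traces each. By Lemma~\ref{4.6}, applied with some of the entries equal to $1$ when necessary, the two functions differ by a null function. Now use Lemma~\ref{4.5}.
\bx

\section{Entropy}\label{s5}

We now turn to icc groups. Recall that two actions are disjoint if their only joining is the product.

\begin{theorem}\label{5.1}
Let $T$ be a free ergodic action of an icc group $G$ which is not disjoint from some mixing Gaussian action. Let $T'$ be any action of a group $\Lambda$, and let $\gamma\colon R_T\to R_{T'}$ be an isomorphism with $\gamma(S_T)=S_{T'}$. Then there exist a unitary $w\in S_{T'}$, an isomorphism $\beta\colon\Lambda\to G$ and a character $\chi$ of $\Lambda$ such that
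$$
\gamma(C_T)=wC_{T'}w^*\qquad\text{and}\qquad\gamma(u_{\beta(s)})=\chi(s)\,wv_sw^*\quad\text{for}\ s\in\Lambda .
$$
In particular, $S_T$ determines $T$.
\end{theorem}

Taking $T'=T$, we obtain for these actions the description of the automorphisms of the pair $(R_T,S_T)$ that was proposed in~\cite{NS} for abelian groups.

Every Bernoulli shift is a factor of the Gaussian action defined by the regular representation. So the theorem applies whenever $T$ has a non-trivial factor in common with a Bernoulli shift. Seward~\cite[Theorem~1.1]{Se} proved that a free ergodic action of a countably infinite group factors onto every Bernoulli shift whose base entropy does not exceed its Rokhlin entropy. This gives

\begin{corollary}\label{5.2}
If $T$ is a free ergodic action of an icc group with positive Rokhlin entropy, then the conclusion of Theorem~\ref{5.1} holds. Consequently, any two free ergodic actions of icc groups with isomorphic inclusions $S_T\subset R_T$ have the same Rokhlin entropy.
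\end{corollary}

For the second statement, note that either both entropies vanish or the first statement applies to one of the actions.

To prove Theorem~\ref{5.1}, choose a non-product joining $\tilde X$ of $X$ with a mixing Gaussian space~$\Omega$. Passing to an ergodic component we may assume that it is ergodic. We use the notation of Section~\ref{s4}, and for $x\in N$ we put $x^\circ=x-E_{N_0}(x)$.

Since the joining is not the product, there is $\xi_0\in L^\infty(\Omega)$ with integral zero such that $b_0=E_B(\xi_0)\ne0$. We have $\xi_0\perp N_0$ and $\la b_0,\xi_0\ra=\|b_0\|_2^2$, so $E(b_0)^\circ\ne0$. By (\ref{e2.1}) there is then also $d_0\in D$ with $E(d_0)^\circ\ne0$.

We need two more remarks. First, integrating out the second Gaussian variable is a conditional expectation of $N^{(2)}$ onto $j_1(N)$, which maps $j_2(y)$ to $E_{N_0}(y)$; similarly for the first variable. Hence for $x,y\in N$
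\begin{equation}\label{e5.1}
\|[j_1(x^\circ),j_2(y^\circ)]\|_2\le\|[j_1(x),j_2(y^\circ)]\|_2\le\|[j_1(x),j_2(y)]\|_2 .
\end{equation}
Secondly, $A'\cap N_0=\C$, because $G$ is icc and $Z$ is ergodic. Hence for $x,x',y\in N$
\begin{equation}\label{e5.2}
\begin{split}
\E_n\la j_1(x)j_2(y_s),j_1(x')j_2(y_s)\ra&=\E_n\tau\bigl(E_{N_0}(x'^*x)\,v_sE_{N_0}(yy^*)v_s^*\bigr)\\
&\to\la x,x'\ra\,\|y\|_2^2 .
\end{split}
\end{equation}

Following Ioana, Popa and Vaes~\cite{IPV}, define the {\it height} of $w\in A$ by $\mathrm{h}(w)=\max_g|w(g)|$. Their Theorem~3.1 states that if $L(G)=L(\Lambda)$ for icc groups and $\inf_s\mathrm{h}(v_s)>0$, then there exist a unitary $w\in L(G)$, an isomorphism $\beta\colon\Lambda\to G$ and a character $\chi$ such that $u_{\beta(s)}=\chi(s)wv_sw^*$ for all $s$. The use of heights in the present problem goes back to~\cite{Io,Bo,CD}.

\begin{lemma}\label{5.3}
Let $x,x',y,y'\in N$ be orthogonal to $N_0$. For every $\eps>0$ there is $c>0$ such that for all unitaries $w\in A$
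$$
\bigl|\la j_1(x)j_2(wyw^*),\,j_2(wy'w^*)j_1(x')\ra\bigr|\le\eps+c\,\mathrm{h}(w).
$$
\end{lemma}

\noindent{\it Proof.} We may assume that $x=\xi fu_h$, $x'=\xi'f'u_{h'}$ and $y=\zeta u_k$. Here $\xi,\xi'\in L^\infty(\Omega)$ have integral zero, $f,f'\in L^\infty(Z)$ have norm at most one, and $\zeta\in L^\infty(Y)$ is orthogonal to $L^2(Z)$. Write $wyw^*=\sum_lz_lu_l$ and $wy'w^*=\sum_lz'_lu_l$, and put $l'=hlh'^{-1}$. Integrating over the first Gaussian variable, we see that the left hand side is at most
$$
\sum_l|\la\xi,\alpha_{l'}(\xi')\ra|\,\|z_l\|_2\,\|z'_{l'}\|_2 .
$$
Since $\Omega$ is mixing, there is a finite set, independent of $w$, such that the terms with $l$ outside this set contribute at most $\eps/2$.

It remains to estimate $\|z_l\|_2$ for a fixed $l$. We have
$$
z_l=\sum_gc_g\alpha_g(\zeta),\qquad c_g=w(g)\overline{w(l^{-1}gk)},
$$
so that $\sum_g|c_g|\le1$ and $|c_g|\le\mathrm{h}(w)^2$. The representation of $G$ on $L^2(Y)\ominus L^2(Z)$ is mixing. So for every $\delta>0$ the set $F$ of those $g$ for which $|\la\alpha_g(\zeta),\zeta\ra|>\delta$ is finite, and
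$$
\|z_l\|_2^2\le\delta+|F|\,\|\zeta\|_2^2\,\mathrm{h}(w)^2 .
$$
Taking $\delta$ small enough we get the result.
\bx

\begin{lemma}\label{5.4}
We have $\inf_s\mathrm{h}(v_s)>0$.
\end{lemma}

\noindent{\it Proof.} Let $x=E(d_0)^\circ$. By Proposition~\ref{4.2} and (\ref{e5.1}), the function $\|[j_1(x),j_2(x_s)]\|_2$ is null. Together with (\ref{e5.2}) this gives
$$
\E_n\la j_1(x)j_2(x_s),j_2(x_s)j_1(x)\ra\to\|x\|_2^4>0 .
$$
So by Lemma~\ref{5.3} we have $\liminf_n\E_n\mathrm{h}(v_s)>0$.

To pass from the average to the infimum, we use the following representation from~\cite{IPV}. Let $\Delta\colon A\to A\bar\otimes A$ be given by $\Delta(u_g)=u_g\otimes u_g$, and let $\Lambda$ act on $L^2(A\bar\otimes A\bar\otimes A)$ by
$$
\rho_s\zeta=(\Delta(v_s)\otimes v_s)\,\zeta\,(v_s\otimes\Delta(v_s))^* .
$$
Put $\psi(s)=\la\rho_s1,1\ra=\sum_g|v_s(g)|^4$. Then $\mathrm{h}(v_s)^4\le\psi(s)\le\mathrm{h}(v_s)^2$. Hence $\lim_n\E_n\psi>0$, and $\rho$ has an invariant unit vector $\zeta$.

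If $\zeta_1$ and $\zeta_2$ are tensor products of three canonical unitaries of $G$, then
$$
\la\rho_s\zeta_1,\zeta_2\ra=\sum_gv_s(g)v_s(g_1)\overline{v_s(g_2)v_s(g_3)},
$$
where each $g_i$ is a fixed two-sided translate of $g$. By H\"older's inequality this is at most $\psi(s)$ in absolute value. Approximating $\zeta$ by a finite linear combination of such vectors, we find $c$ such that $1=\la\rho_s\zeta,\zeta\ra\le\frac12+c\,\psi(s)$ for all $s$.
\bx

By the theorem of Ioana, Popa and Vaes we may now conjugate $D$ and the $v_s$ by a unitary in $A$, and remove a character, so that $\Lambda=G$ and $v_g=u_g$. It remains to prove that $D=B$. In what follows $y_g=u_gyu_g^*$, and null functions are functions on $G$.

\begin{lemma}\label{5.5}
Let $x,y\in\tilde M$ be such that $E(y)^\circ\ne0$ and $x$ commutes with $y_g$ for all $g\in G$. Then $E(x)\in L^\infty(Y)$.
\end{lemma}

\noindent{\it Proof.} Put $z=E(y)^\circ$, $x_0=E(x)$ and $x_1=x_0-E_{L^\infty(Y)}(x_0)$. By Proposition~\ref{4.2} and (\ref{e5.1}), the function $\|[j_1(x_0),j_2(z_g)]\|_2$ is null. So by (\ref{e5.2})
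\begin{equation}\label{e5.3}
\E_n\la j_1(x_1)j_2(z_g),\,j_2(z_g)j_1(x_0)\ra\to\|x_1\|_2^2\,\|z\|_2^2 .
\end{equation}
We shall show that the inner product on the left is a null function, whence $x_1=0$.

We may replace $x_1$ by $bu_h$ with $h\ne e$, and $x_0$ by $b'u_{h'}$, where $b,b'\in L^\infty(Y)$. We may also replace the two occurrences of $z$ by $\eta fu_k$ and $\eta'f'u_{k'}$, where $\eta,\eta'\in L^\infty(\Omega)$ have integral zero and $f,f'\in L^\infty(Z)$. Integrating over the second Gaussian variable, we see that the inner product is bounded by a constant multiple of
$$
|\la\alpha_{hg}(\eta),\alpha_g(\eta')\ra|=|\la\alpha_{g^{-1}hg}(\eta),\eta'\ra| .
$$
Since $\Omega$ is mixing, it suffices to know that the indicator function of $\{g\mid g^{-1}hg=t\}$ is null for each $t\ne e$. This function is a matrix coefficient of the conjugation representation on $\ell^2(G\setminus\{e\})$, which has no non-zero invariant vectors because $G$ is icc.
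\bx

\noindent{\it Proof of Theorem~\ref{5.1}.} Since the $u_g$ normalize $D$, we have $E(d_0)^\circ\ne0$ for some $d_0\in D$, as before. Lemma~\ref{5.5} with $y=d_0$ shows that $E(D)\subset L^\infty(Y)$. Hence for $d\in D$ and $h\ne e$
$$
\la du_h,b_0\ra=\la du_h,\xi_0\ra=\la E(d)u_h,\xi_0\ra=0 .
$$
By (\ref{e2.1}) this means that $b_0\in D$.

Now let $d=\sum_hd_hu_h\in D$, with $d_h\in B$. The elements $\alpha_g(b_0)$ lie in $B\cap D$. So they commute with $d$, hence with each $d_hu_h$, and hence with each $|d_h|^2u_h$. Lemma~\ref{5.5} with $y=b_0$ gives $E(|d_h|^2)u_h\in L^\infty(Y)$. For $h\ne e$ this forces $E(|d_h|^2)=0$, that is, $d_h=0$. Thus $D\subset B$, and $D=B$ by (\ref{e2.1}).
\bx

The assumption in Theorem~\ref{5.1} cannot be replaced by weak mixing, as the following elementary example shows. Let $F$ be an abelian group of order four, and let the icc group $F\wr\Z$ act on $F^\Z$ by translations and the shift. The action is free and weakly mixing. Since $L(F)$ is a masa in $\ell^\infty(F)\rtimes F=M_4(\C)$, the inclusion $S_T\subset R_T$ is isomorphic to
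$$
\Bigl(\bigotimes_\Z\C^4\Bigr)\rtimes\Z\subset\Bigl(\bigotimes_\Z M_4(\C)\Bigr)\rtimes\Z
$$
for both $F=\Z/4\Z$ and $F=(\Z/2\Z)^2$. The two wreath products are not isomorphic.

The actions that escape both of our methods are those which have neither a sufficiently thin spectrum nor a suitable joining with a Gaussian action. We have not been able to decide the following cases, the second of which was raised in~\cite{CD}.

\medskip\noindent
{\bf Problem.} Does $S_T$ determine $T$ for every weakly mixing transformation? Does it do so for every free mixing action of an icc group?

\begin{thebibliography}{IPV}

\bibitem[Bo]{Bo} R.~Boutonnet, {\it W$^*$-superrigidity of mixing Gaussian actions of rigid groups}, Adv. Math. {\bf 244} (2013), 69--90.

\bibitem[CD]{CD} I.~Chifan, S.~Das, {\it Rigidity results for von Neumann algebras arising from mixing extensions of profinite actions of groups on probability spaces}, Math. Ann. {\bf 378} (2020), 907--950.

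\bibitem[Da]{Da} A.~I.~Danilenko, {\it A survey on spectral multiplicities of ergodic actions}, Ergodic Theory Dynam. Systems {\bf 33} (2013), 81--117.

\bibitem[FW]{FW} M.~Foreman, B.~Weiss, {\it An anti-classification theorem for ergodic measure preserving transformations}, J. Eur. Math. Soc. {\bf 6} (2004), 277--292.

\bibitem[Gl]{Gl} E.~Glasner, {\it Ergodic theory via joinings}, Math. Surveys Monogr. {\bf 101}, Amer. Math. Soc., 2003.

\bibitem[Io]{Io} A.~Ioana, {\it W$^*$-superrigidity for Bernoulli actions of property (T) groups}, J. Amer. Math. Soc. {\bf 24} (2011), 1175--1226.

\bibitem[IPV]{IPV} A.~Ioana, S.~Popa, S.~Vaes, {\it A class of superrigid group von Neumann algebras}, Ann. of Math. {\bf 178} (2013), 231--286.

\bibitem[KL]{KL} D.~Kerr, H.~Li, {\it Ergodic theory: independence and dichotomies}, Springer, 2016.

\bibitem[NS]{NS} S.~Neshveyev, E.~St{\o}rmer, {\it Ergodic theory and maximal abelian subalgebras of the hyperfinite factor}, J. Funct. Anal. {\bf 195} (2002), 239--261.

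\bibitem[Po1]{Po1} S.~Popa, {\it Strong rigidity of II$_1$ factors arising from malleable actions of w-rigid groups, II}, Invent. Math. {\bf 165} (2006), 409--451.

\bibitem[Po2]{Po2} S.~Popa, {\it Cocycle and orbit equivalence superrigidity for malleable actions of w-rigid groups}, Invent. Math. {\bf 170} (2007), 243--295.

\bibitem[Ry]{Ry} V.~V.~Ryzhikov, {\it Homogeneous spectrum, disjointness of convolutions, and mixing properties of dynamical systems}, arXiv:1206.6093.

\bibitem[Se]{Se} B.~Seward, {\it Positive entropy actions of countable groups factor onto Bernoulli shifts}, J. Amer. Math. Soc. {\bf 33} (2020), 57--101.

\bibitem[Zi]{Zi} R.~J.~Zimmer, {\it Ergodic actions with generalized discrete spectrum}, Illinois J. Math. {\bf 20} (1976), 555--588.

\end{thebibliography}

\end{document}
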